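\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,bm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\T{\mathsf T}
\def\sM{\mathsf M}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\e{\mathbf e}
\def\va{\mathbf a}
\def\vx{\mathbf x}
\def\vy{\mathbf y}
\def\bphi{\bm{\varphi}}
\def\eps{\varepsilon}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cJ{\mathcal J}
\def\cN{\mathcal N}
\def\cQ{\mathcal Q}
\def\cS{\mathcal S}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\cX{\mathcal X}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\lle{\preccurlyeq}
\def\gge{\succcurlyeq}

\begin{document}

\title[Weighted quadratic Weyl sums]{Weighted quadratic Weyl sums beyond the mean value exponent}
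\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $|a_n|\le n^{o(1)}$. We show that for almost all $x$ the sums $\sum_{n\le N}a_n\exp(2\pi i(xn+yn^2))$ are at most $N^{4/5+o(1)}$, uniformly in $y$. This improves the exponent $6/7$ of Chen and Shparlinski (2019), and also the best known exponent $5/6$, which follows from work of Moyua and Vega (2008). The proof gives a sharp $L^5$ maximal estimate, and almost everywhere convergence for the Schr\"odinger equation on the circle with data in $H^s$, $s>3/10$, in place of $s>1/3$. The conjectured exponents $3/4$ and $1/4$ remain open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Put $\e(z)=\exp(2\pi iz)$ and $\T=\R/\Z$. Two kinds of estimates are available for the Weyl sums
$$
\sum_{n=1}^N\e(u_1n+\ldots+u_dn^d).
$$
Pointwise bounds need a Diophantine condition, and for large $d$ they save only a small power of $N$. The Vinogradov mean value theorem, proved by Bourgain, Demeter and Guth~\cite{BDG} and by Wooley~\cite{Wool2}, gives square root cancellation, but only on average over all the coefficients. Flaminio and Forni~\cite{FlFo} and Wooley~\cite{Wool1} initiated the study of an intermediate problem, in which some coefficients are typical and the others are arbitrary.

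\subsection{Set-up and previous results}
Let $\bphi=(\varphi_1,\ldots,\varphi_d)\in\Z[T]^d$ consist of nonconstant polynomials with nonzero Wronskian, let $1\le k<d$, and let $\va=(a_n)$ be complex weights. For $\vx\in[0,1)^k$ and $\vy\in[0,1)^{d-k}$ put
$$
T_{\va,\bphi}(\vx,\vy;N)=\sum_{n=1}^Na_n\e\Bigl(\sum_{j=1}^kx_j\varphi_j(n)+\sum_{j=1}^{d-k}y_j\varphi_{k+j}(n)\Bigr).
$$
We call $\Gamma$ \emph{admissible} for $(\bphi,k)$ if, for every sequence with $|a_n|\le n^{o(1)}$ and for almost all $\vx$,
$$
\sup_{\vy}|T_{\va,\bphi}(\vx,\vy;N)|\le N^{\Gamma+o(1)},\qquad N\to\infty.
$$
Write $\sigma=\deg\varphi_{k+1}+\ldots+\deg\varphi_d$. Chen and Shparlinski~\cite[Theorem~2.1]{ChSh} proved that
\begin{equation}\label{eq:CS}
\Gamma=\frac12+\frac{2\sigma+d-k}{2d^2+4d-2k}
\end{equation}
is admissible. When one of $\varphi_{k+1},\ldots,\varphi_d$ is linear they obtained the smaller value
\begin{equation}\label{eq:MV}
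\Gamma_0=\frac12+\frac{\sigma}{d(d+1)},
\end{equation}
see~\cite[Theorem~2.3]{ChSh}. For the classical unweighted sums, Chen, Miao, Yuan and Zhao~\cite{CMYZ} have recently reached~\eqref{eq:MV} without this restriction. We call $\Gamma_0$ the \emph{mean value exponent}. It is what the mean value theorem gives if one allows all the large values of the sum to occur at different $\vx$.

Our subject is the first case of the problem, namely $d=2$, $k=1$ and
$$
T_\va(x,y;N)=\sum_{n=1}^Na_n\e(xn+yn^2).
$$
Here~\eqref{eq:CS} equals $6/7$ and~\eqref{eq:MV} equals $5/6$. The admissibility of $5/6$ follows from the estimate
\begin{equation}\label{eq:MoVe}
\Bigl\|\sup_{y}|T_\va(\cdot,y;N)|\Bigr\|_{L^6(\T)}\le N^{1/3+o(1)}\|\va\|_2,\qquad \|\va\|_2^2=\sum_{n=1}^N|a_n|^2,
\end{equation}
which Moyua and Vega~\cite{MoVe} derived from Bourgain's sixth moment bound~\cite{Bour}. For the particular weights $a_n=1$ the true exponent is $3/4$, by results of Barron~\cite{Barr} and Baker~\cite{Bak}.

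The same exponent is expected for all weights. More precisely, with $\lambda$ denoting Lebesgue measure, Demeter~\cite{Dem} conjectured that
\begin{equation}\label{eq:Dem}
\lambda\Bigl(\bigl\{x\in\T:\ \sup_y|T_\va(x,y;N)|\ge V\|\va\|_2\bigr\}\Bigr)\le N^{1+o(1)}V^{-4}
\end{equation}
for all $V\ge N^{1/4}$, and he proved this for $V\ge N^{7/20+o(1)}$. Since $7/20>1/3$, this does not lower the exponent $5/6$.

In closely related problems the mean value exponent is in fact optimal. Fu, Ren and Wang~\cite{FRW} showed this when the squares are replaced by a general uniformly convex sequence. Cen, Gao and Zhang~\cite{CGZ} and Gottlieb Fenves and Tan~\cite{GFT} showed it for the analogue of~\eqref{eq:MoVe} on tori of dimension at least two. Whether it is optimal in dimension one is discussed as an open question in~\cite{GFT}. We show that it is not.

\subsection{An overview of our results and tools}
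We prove that
\begin{itemize}
\item[(i)] the exponent $4/5$ is admissible;
\item[(ii)] the conjectured bound~\eqref{eq:Dem} holds for $V\ge N^{1/3}$;
\item[(iii)] the norm $L^6$ and the exponent $1/3$ in~\eqref{eq:MoVe} can be replaced by $L^5$ and $3/10$.
\end{itemize}

We make no use of the mean value theorem. Following Demeter~\cite{Dem}, we apply duality to pass to a graph. Its vertices are points $(x,y)$ at which the sum is large, and its edges are the pairs whose difference is close to a rational point. The idea of studying common factors of the denominators along the edges is also taken from~\cite{Dem}.

The new ingredient is Lemma~\ref{lem:graph}, which bounds the number of edges. Its proof isolates a set of vertices whose differences share one denominator $q$, and shows that any other vertex is joined to this set through few denominators. It then applies a counting argument of Bourgain~\cite{Bour}, which combines Fourier expansion with the divisor bound, first on the circle and then modulo a divisor of $q$. The second application is what takes us past $5/6$.

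\section{Main results}

\subsection{Bounds for almost all linear coefficients}

\begin{theorem}\label{thm:ae}
Let $\bphi=(\varphi_1,\varphi_2)\in\Z[T]^2$ with $\deg\varphi_1=1$ and $\deg\varphi_2=2$, and let $|a_n|\le n^{o(1)}$. Then for almost all $x\in[0,1)$ we have
$$
\sup_{y\in\T}|T_{\va,\bphi}(x,y;N)|\le N^{4/5+o(1)},\qquad N\to\infty.
$$
\end{theorem}

We also bound the Hausdorff dimension of the exceptional set $\cX_{\va,\bphi,\alpha}$, which consists of those $x\in[0,1)$ for which $\sup_y|T_{\va,\bphi}(x,y;N)|\ge N^\alpha$ for infinitely many $N$.

\begin{theorem}\label{thm:dim}
Under the conditions of Theorem~\ref{thm:ae},
$$
\dim\cX_{\va,\bphi,\alpha}\le
\begin{cases}
9-10\alpha,& 4/5<\alpha\le5/6,\\
4-4\alpha,& 5/6\le\alpha<1.
\end{cases}
$$
\end{theorem}

The second bound is attained for $a_n=1$, see Section~\ref{sec:lower}.

\subsection{Large values and the maximal operator}
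Both theorems follow from a result with no restriction on the size of the weights. Put
$$
\sM_\va(x;N)=\max_{1\le M\le N}\,\sup_{y\in\T}|T_\va(x,y;M)|.
$$

\begin{theorem}\label{thm:cover}
Let $a_1,\ldots,a_N$ be complex numbers, not all zero, and let $V>0$. The set $\{x\in\T:\ \sM_\va(x;N)\ge V\|\va\|_2\}$ can be covered by at most
$$
N^{o(1)}\left(N^2V^{-4}+N^4V^{-10}\right)
$$
arcs of length $1/N$, uniformly in $\va$ and $V$. In particular, \eqref{eq:Dem} holds for $V\ge N^{1/3}$.
\end{theorem}

\begin{cor}\label{cor:Lp}
For any fixed $p\ge5$, uniformly in $\va$,
$$
\|\sM_\va(\cdot\,;N)\|_{L^p(\T)}\le N^{1/2-1/p+o(1)}\|\va\|_2.
$$
\end{cor}

The exponent is best possible, as one sees by taking $a_n=1$, $y=0$ and $|x|\le1/(10N)$. The range given by~\eqref{eq:MoVe} is $p\ge6$.

\subsection{The Schr\"odinger equation on the circle}
Carleson's problem on $\T$ asks for which $s$ the solution with data in the Sobolev space $H^s(\T)$ converges almost everywhere to its data. By~\cite{MoVe}, the condition $s>1/3$ is sufficient.

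\begin{cor}\label{cor:Carl}
Let $f\in H^s(\T)$ with $s>3/10$. For almost all $x$, the symmetric partial sums of
$$
u(x,t)=\sum_{n\in\Z}\widehat f(n)\e(nx+n^2t)
$$
converge uniformly in $t$, and $u(x,t)\to f(x)$ as $t\to0$.
\end{cor}

\section{Preliminaries}

\subsection{Notation and conventions}
The symbols $O$, $\ll$ and $\gg$ have their usual meaning. We write $A\lle B$, or $B\gge A$, if for each $\eps>0$ we have $A\le C(\eps)N^\eps B$, where $C(\eps)$ depends only on $\eps$. Thus $\log N\lle1$, and a positive integer $n\le N^{O(1)}$ has $\lle1$ divisors.

The distance from $\xi$ to the nearest integer is $\|\xi\|$. Points of $\T$ are \emph{$\delta$-separated} if their mutual distances are at least $\delta$. We often use the fact that distinct fractions modulo $1$ with denominators at most $Q$ are $Q^{-2}$-separated.

\subsection{Smoothed Gauss sums}
Put
$$
K(x,y)=\sum_{n\in\Z}\exp(-\pi n^2/N^2)\,\e(xn+yn^2).
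$$
We need the following form of the standard major arc estimate.

\begin{lemma}\label{lem:Gauss}
Let $N$ be large and let $|K(x,y)|\ge1$. Then there are $H,Z\in\{1,2,4,\ldots\}$ and integers $b,c,q$ such that
\begin{equation}\label{eq:arc}
H\le q<2H,\quad \gcd(c,q)=1,\quad \Bigl\|x-\frac bq\Bigr\|\le\frac ZN,\quad \Bigl\|y-\frac cq\Bigr\|\le\frac Z{N^2},
\end{equation}
and $K(x,y)\ll N(HZ)^{-1/2}\log N$.
\end{lemma}

\begin{proof}
By Dirichlet's theorem, $y=c/q+\xi$ with $\gcd(c,q)=1$, $q\le N$ and $|\xi|\le1/(qN)$. Put $w=N^{-2}-2i\xi$ and $z=N^2|w|$. Then
$$
z\ge1,\qquad qz\le3N,\qquad |\xi|\le z/N^2,\qquad \operatorname{Re}(1/w)=N^2/z^2.
$$
Poisson summation in each residue class modulo $q$ gives
$$
K(x,y)=\frac{1}{q\sqrt w}\sum_{b\in\Z}\exp\left(-\frac{\pi(x-b/q)^2}{w}\right)\sum_{r=1}^q\e\left(\frac{cr^2+br}{q}\right).
$$
The inner sum has modulus at most $\sqrt{2q}$, and the numbers $N(x-b/q)/z$ form a progression with difference at least $1/3$. Hence
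$$
K(x,y)\ll N(qz)^{-1/2}\exp(-\delta^2N^2/z^2),\qquad \delta=\min_{b\in\Z}|x-b/q|.
$$
Since $|K(x,y)|\ge1$, we have $\delta\le zN^{-1}\log N$. We now choose $H$ and $Z$ with $H\le q<2H$ and $z\log N\le Z<2z\log N$.
\end{proof}

\subsection{Small fractional parts of products}
The next lemma is a version of Bourgain's divisor argument from~\cite{Bour}.

\begin{lemma}\label{lem:div}
Fix $C\ge1$ and $\eps>0$, and let $M,Y\ge1$. Let $(\theta_j)_{j\in\cJ}$ be a family in $\T$ with at most $C$ members in any arc of length $1/M$. Let $\cN$ be a set of nonzero integers $n$ with $|n|\le CM/Y$. Then, for any nonnegative $w_j$ and $z_n$,
\begin{equation}\label{eq:div1}
\sum_{n\in\cN}\ \sum_{\substack{i,j\in\cJ\\ \|n(\theta_i-\theta_j)\|\le C/Y}}w_iw_j\ll\frac{\#\cN}{Y}\Bigl(\sum_jw_j\Bigr)^2+\frac{M^{1+\eps}}{Y}\sum_jw_j^2
\end{equation}
and
\begin{equation}\label{eq:div2}
\sum_{n\in\cN}\ \sum_{\substack{j\in\cJ\\ \|n\theta_j\|\le C/Y}}z_n\ll\frac{\#\cJ}{Y}\sum_nz_n+\Bigl(\frac{M^{1+\eps}\#\cJ}{Y}\sum_nz_n^2\Bigr)^{1/2}.
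\end{equation}
\end{lemma}

\begin{proof}
Let $P=\lceil Y/(4C)\rceil$. The function
$$
\Phi(\xi)=\Bigl|\frac1P\sum_{h=1}^P\e(h\xi)\Bigr|^2=\frac1P\sum_{|h|<P}\Bigl(1-\frac{|h|}{P}\Bigr)\e(h\xi)
$$
is nonnegative, and $\Phi(\xi)\gg1$ for $\|\xi\|\le C/Y$. Put $W(\ell)=\sum_jw_j\e(\ell\theta_j)$. The family $(\theta_j)$ splits into $O(1)$ subfamilies that are $1/M$-separated. So the divisor bound and the dual form of the large sieve inequality (see~\cite[Chapter~7]{IwKow}) give
\begin{equation}\label{eq:LS}
\sum_{n\in\cN}\sum_{0<|h|<P}|W(hn)|^2\ll M^\eps\sum_{|\ell|\le M}|W(\ell)|^2\ll M^{1+\eps}\sum_jw_j^2.
\end{equation}

After majorising by $\Phi$, the left side of~\eqref{eq:div1} is
$$
\ll \frac1Y\sum_{n\in\cN}\sum_{|h|<P}|W(hn)|^2.
$$
We separate the term $h=0$ and apply~\eqref{eq:LS}. Similarly, with all $w_j=1$, the left side of~\eqref{eq:div2} is
$$
\ll \frac1Y\sum_{n\in\cN}z_n\sum_{|h|<P}|W(hn)|.
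$$
We separate $h=0$ and apply the Cauchy inequality and~\eqref{eq:LS} to the remaining terms.
\end{proof}

\subsection{Counting rational differences}
For $u\in\T^2$ we write $u=(x_u,y_u)$.

\begin{lemma}\label{lem:graph}
Let $1\le H\le N$ be integers. Let $\cW\subseteq\T^2$ be a set of at most $R$ points, such that any arc of length $1/N$ contains $x_u$ for at most $8$ points $u\in\cW$. Let $E$ be the number of pairs $(u,v)\in\cW^2$ for which there are integers $b,c,q$ with $H\le q<2H$, $\gcd(c,q)=1$ and
\begin{equation}\label{eq:edge}
\Bigl\|x_u-x_v-\frac bq\Bigr\|\le\frac1N,\qquad \Bigl\|y_u-y_v-\frac cq\Bigr\|\le\frac1{N^2}.
\end{equation}
Then
$$
E\lle R^{3/2}H^{1/2}+R^{7/4}H^{5/8}N^{-1/4}.
$$
\end{lemma}

\begin{proof}
We may assume that $R=\#\cW$, so that $R\le8N$. Put $\rho=E/R^2\le1$. It suffices to show that, for fixed $\eta>0$ and large $N$, the inequalities
\begin{equation}\label{eq:contra}
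\rho^2\ge N^{\eta}\frac HR\qquad\text{and}\qquad\rho^8\ge N^\eta\frac{H^5}{R^2N^2}
\end{equation}
cannot both hold. Suppose that they do. The first one gives
\begin{equation}\label{eq:small}
H/N\le8N^{-\eta}\rho^2,
\end{equation}
and in particular $H=o(N)$.

We call the pairs counted by $E$ \emph{edges}, and we call $q$ the \emph{modulus} of the edge. If $(u,v)$ is an edge, then $(v,u)$ is an edge with the same modulus. For $0\le j<N^2$ define the \emph{row}
$$
\cF_j=\{u\in\cW:\ j/N^2\le y_u<(j+1)/N^2\}.
$$
An edge in $\cF_i\times\cF_j$ satisfies
\begin{equation}\label{eq:rows}
\|(i-j)/N^2-c/q\|\le2/N^2.
\end{equation}
Since $H=o(N)$, at most one reduced fraction $c/q$ modulo $1$ with $q<2H$ has this property. So the modulus of an edge is unique, and it depends only on the two rows. Let $\cN_q(u)$ be the set of $v$ such that $(u,v)$ is an edge of modulus $q$.

\medskip
\noindent\emph{Step 1. A set of vertices with a common denominator.}
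By symmetry and the dyadic pigeonhole principle, there are a number $\beta\ge1$ and a set $\cE_0$ of $E_0\gge E$ edges such that every $(u,v)\in\cE_0$, of modulus $q$ say, satisfies
\begin{equation}\label{eq:beta}
\beta\le\#\cN_q(u)<2\beta\qquad\text{and}\qquad\#\cN_q(v)<2\beta.
\end{equation}

Let $\Sigma$ be the sum of $(\#\cF_i\,\#\cF_j)^{1/2}$ over the pairs $(i,j)$ for which $\cF_i\times\cF_j$ contains an edge. By~\eqref{eq:rows}, we can apply~\eqref{eq:div1} with $M=N^2$, $Y=N^2/H$, $\theta_j=j/N^2$ and $w_j=(\#\cF_j)^{1/2}$. This gives
$$
\Sigma\lle H^2R^2N^{-2}+HR\ll HR.
$$
Define $m>0$ by $(2m\beta)^{1/2}\Sigma=E_0/4$. Then
\begin{equation}\label{eq:m}
m\beta\gge\rho^2R^2/H^2.
\end{equation}

We partition the edges $(u,v)\in\cE_0$ into classes in three ways, and assign a threshold to each partition:
\begin{itemize}
\item[(a)] by $v$, with threshold $E_0/(4R)$;
\item[(b)] by $u$ and the modulus, with threshold $\beta E_0/(4E)$;
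\item[(c)] by $u$ and the row of $v$, with threshold $m$.
\end{itemize}
As long as some class is nonempty and has fewer remaining edges than its threshold, we delete all its remaining edges.

There are at most $R$ classes of type~(a) and, by~\eqref{eq:beta}, at most $E/\beta$ classes of type~(b). So each of these two types deletes at most $E_0/4$ edges. From $\cF_i\times\cF_j$, type~(c) deletes at most $m\#\cF_i$ edges. On the other hand, all the edges in $\cF_i\times\cF_j$ have the same modulus, so by~\eqref{eq:beta} at most $2\beta\#\cF_j$ of them lie in $\cE_0$. Taking the geometric mean of the two bounds, we see that type~(c) deletes at most $(2m\beta)^{1/2}\Sigma=E_0/4$ edges in all.

Thus a nonempty set $\cE_1$ of edges survives. We fix a surviving class of type~(b), given by a vertex $u_0$ and a modulus $q$, and put
$$
\cC=\{v\in\cN_q(u_0):\ (u_0,v)\in\cE_1\}.
$$
This set has the following properties.
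\begin{itemize}
\item[(P1)] We have $\#\cC\gge\beta$.
\item[(P2)] For each $v\in\cC$ there are $\gge\rho R$ edges $(u,v)\in\cE_1$, and fewer than $2\beta$ of them have any given modulus.
\item[(P3)] Each row that meets $\cC$ contains at least $m$ points of $\cC$.
\end{itemize}
For $v\in\cC$ there are residues $b_v,c_v$ modulo $q$ such that, modulo $1$,
\begin{equation}\label{eq:bv}
x_v\equiv x_{u_0}+\frac{b_v}q+O\Bigl(\frac1N\Bigr),\qquad y_v\equiv y_{u_0}+\frac{c_v}q+O\Bigl(\frac1{N^2}\Bigr).
\end{equation}
Points of $\cC$ in the same row have the same $c_v$. By the hypothesis on $\cW$, each residue modulo $q$ equals $b_v$ for $O(1)$ points $v\in\cC$.

\medskip
\noindent\emph{Step 2. Each vertex is joined to few blocks of $\cC$.}
For a divisor $g$ of $q$, consider the edges $(u,v)\in\cE_1$ with $v\in\cC$ whose modulus $r$ satisfies $\gcd(r,q)=g$. By~(P2) and the divisor bound, we can choose $g$ so that these edges form a set $\cE_2$ with
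$$
\#\cE_2=\rho_1R\,\#\cC,\qquad\rho_1\gge\rho.
$$
We write $q=gq'$, and $r=gr'$ for the modulus $r$ of an edge in $\cE_2$. Note that $\gcd(q',r')=1$.

We split $\cC$ into \emph{blocks} according to the residue of $c_v$ modulo $q'$. By~(P3), each block has at least $m$ points. For a block $\cB$ and $u\in\cW$ put
$$
\cB(u)=\{v\in\cB:\ (u,v)\in\cE_2\}.
$$
We claim that, for each $u$:
\begin{itemize}
\item[(i)] the set $\cB(u)$ is nonempty for at most $L$ blocks $\cB$, where
\begin{equation}\label{eq:L}
L=C_0\left(1+\frac{H^3}{g^2N^2}\right)
\end{equation}
with an absolute constant $C_0$;
\item[(ii)] for each block $\cB$, all the edges $(u,v)$ with $v\in\cB(u)$ have the same modulus.
\end{itemize}

To see this, let $(u,v)\in\cE_2$ have modulus $r$, and let $c/r$ be the reduced fraction in~\eqref{eq:edge}. Put $\xi=y_u-y_{u_0}$. By~\eqref{eq:bv} we have $\xi\equiv c/r+c_v/q+O(N^{-2})$ modulo $1$. Multiplying by $q$ and by $g$, we obtain
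\begin{align}
q\xi&\equiv \frac{q'c}{r'}+O\Bigl(\frac H{N^2}\Bigr)\pmod1,\label{eq:timesq}\\
g\xi&\equiv \frac{c}{r'}+\frac{c_v}{q'}+O\Bigl(\frac g{N^2}\Bigr)\pmod1.\label{eq:timesg}
\end{align}
The fraction $q'c/r'$ is reduced, and $r'<2H/g$. So~\eqref{eq:timesq} leaves at most $L$ possibilities for this fraction modulo $1$. Each of them determines $r'$, and then $c$ modulo $r'$. Since $g/N^2=o(1/q')$, the relation~\eqref{eq:timesg} now determines $c_v$ modulo $q'$. This proves~(i).

Conversely, if the block of $v$ is given, then~\eqref{eq:timesg} determines $c/r'$ modulo $1$ up to an error $O(g/N^2)=o(g^2/H^2)$. Hence it determines the reduced fraction $c/r'$, and~(ii) follows.

Call $u$ \emph{heavy} for $\cB$ if
$$
\#\cB(u)\ge\nu(\cB),\qquad\text{where}\quad\nu(\cB)=\frac{\rho_1}4\Bigl(\#\cB+\frac{\#\cC}L\Bigr).
$$
By~(i), the pairs $(u,\cB)$ with $u$ not heavy for $\cB$ account for at most $\rho_1R\,\#\cC/2$ edges of $\cE_2$. As the blocks partition $\cC$, there is a block $\cB$ with
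\begin{equation}\label{eq:heavy}
\sum_{u\ \text{heavy for}\ \cB}\#\cB(u)\ge\frac12\rho_1R\,\#\cB.
\end{equation}
We fix this block and write $B=\#\cB$ and $\nu=\nu(\cB)$. By~(P1),
\begin{equation}\label{eq:nu}
\nu\gge\rho B,\qquad\nu\gge\rho\beta/L,\qquad B\ge m.
\end{equation}

By~(ii), each heavy $u$ has a well-defined modulus. Let $\cQ$ be the set of these moduli. For $r\in\cQ$, let $\cV_r$ be the union of the sets $\cB(u)$ over the heavy $u$ of modulus $r$. From~\eqref{eq:heavy} and~(P2) we derive
\begin{equation}\label{eq:Q}
\sum_{r\in\cQ}\#\cV_r\gge\frac{\rho RB}\beta,\qquad\text{and hence}\qquad\#\cQ\gge\frac{\rho R}\beta.
\end{equation}
If $u$ is heavy of modulus $r$, then~\eqref{eq:edge} also gives
\begin{equation}\label{eq:close}
\|r(x_v-x_{v'})\|\le4H/N,\qquad v,v'\in\cB(u).
\end{equation}

\medskip
\noindent\emph{Step 3. Counting on the circle.}
For $r\in\cQ$, let $I_r$ be the number of pairs $(v,v')\in\cB^2$ with $\|r(x_v-x_{v'})\|\le4H/N$. By~\eqref{eq:close} and~\eqref{eq:nu},
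$$
I_r\ge\nu\,\#\cV_r\ge\nu^2\gge\rho^2B^2.
$$
We apply~\eqref{eq:div1} to the points $x_v$, $v\in\cB$, with $M=N$, $Y=N/H$ and unit weights. For any $\eps>0$ we obtain
$$
\sum_{r\in\cQ}I_r\ll\frac HNB^2\#\cQ+N^\eps HB.
$$
By~\eqref{eq:small}, the first term on the right is of smaller order than the left side, so it can be dropped. Therefore $\nu\sum_r\#\cV_r\lle HB$. Together with~\eqref{eq:nu} and~\eqref{eq:Q}, this gives
$$
\rho^2R\lle HL.
$$
By the first inequality in~\eqref{eq:contra} we conclude that $L\gge N^\eta$. So the second term in~\eqref{eq:L} dominates, that is,
\begin{equation}\label{eq:L2}
g^2L\ll H^3/N^2.
\end{equation}

\medskip
\noindent\emph{Step 4. Counting modulo $q'$.}
Put $s=\lceil\nu\rceil$ and $\kappa=s/B$, so that $\kappa\gge\rho$. For each $r\in\cQ$ we choose a heavy $u$ of modulus $r$ and a set $\cS_r\subseteq\cB(u)$ with exactly $s$ elements. By the Cauchy inequality,
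$$
\sum_{r_0,r\in\cQ}\#(\cS_{r_0}\cap\cS_r)=\sum_{v\in\cB}\bigl(\#\{r:\ v\in\cS_r\}\bigr)^2\ge\frac{(s\,\#\cQ)^2}{B}.
$$
So there is $r_0\in\cQ$ with $\sum_r\#(\cS_{r_0}\cap\cS_r)\ge\kappa s\,\#\cQ$. A second use of the Cauchy inequality gives
$$
\sum_{r\in\cQ}\bigl(\#(\cS_{r_0}\cap\cS_r)\bigr)^2\ge\kappa^2s^2\#\cQ.
$$
Hence there is $v_0\in\cS_{r_0}$ such that
\begin{equation}\label{eq:I}
I=\#\{(v,r)\in\cS_{r_0}\times\cQ:\ v,v_0\in\cS_r\}\ge\kappa^2s\,\#\cQ.
\end{equation}

We now bound $I$ from above. If $v,v_0\in\cS_r$, then~\eqref{eq:bv} and~\eqref{eq:close} show that
\begin{equation}\label{eq:modq}
\left\|\frac{r'(b_v-b_{v_0})}{q'}\right\|\ll\frac HN.
\end{equation}
For $v\in\cS_{r_0}$, let $n_v$ be a residue of $r_0'(b_v-b_{v_0})$ modulo $q'$ of least absolute value. Taking $r=r_0$ in~\eqref{eq:modq}, we find that $n_v\ll q'H/N$. The value $n_v$ determines $b_v$ modulo $q'$, so the numbers
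$$
z_n=\#\{v\in\cS_{r_0}:\ n_v=n\}
$$
satisfy $z_n\ll g$ and $\sum_nz_n=s$.

Let $t$ be an inverse of $r_0'$ modulo $q'$, and put $\theta_r=tr'/q'$ for $r\in\cQ$. The integers $r'$ lie in $[H/g,2H/g)$, an interval of length at most $q'$. Hence they are distinct modulo $q'$, and the points $\theta_r$ are $1/q'$-separated. In this notation, \eqref{eq:modq} reads
$$
\|n_v\theta_r\|\ll H/N.
$$
The pairs with $n_v=0$ contribute $O(g\,\#\cQ)$ to $I$. To the other pairs we apply~\eqref{eq:div2} with $M=q'$ and $Y=N/H$. Since $\sum_nz_n^2\ll gs$ and $gq'<2H$, we obtain
$$
I\ll g\,\#\cQ+\frac HNs\,\#\cQ+N^\eps\Bigl(\frac{H^2}Ns\,\#\cQ\Bigr)^{1/2}.
$$
By~\eqref{eq:small} and~\eqref{eq:I}, the middle term can be dropped. Thus
\begin{equation}\label{eq:alt}
\text{either}\quad\rho^2\nu\lle g\qquad\text{or}\quad\rho^4\nu\,\#\cQ\lle H^2/N.
\end{equation}

Suppose that the first alternative holds. From~\eqref{eq:nu} and~\eqref{eq:m} we have
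$$
\nu^2\gge\rho m\cdot\frac{\rho\beta}L\gge\frac{\rho^4R^2}{H^2L}.
$$
So~\eqref{eq:L2} gives $\rho^8R^2\lle H^2g^2L\ll H^5/N^2$.

Suppose that the second alternative holds. From~\eqref{eq:nu} and~\eqref{eq:Q} we have $\nu\,\#\cQ\gge\rho^2R/L$. So~\eqref{eq:L2} gives $\rho^6R\lle H^2L/N\ll H^5/N^3$. Since $\rho\le1$ and $R\le8N$, we again get $\rho^8R^2\lle H^5/N^2$.

In both cases we contradict the second inequality in~\eqref{eq:contra}.
\end{proof}

\subsection{Distribution of large values}

\begin{lemma}\label{lem:large}
Let $N$ be a power of $2$, let $\|\va\|_2=1$ and let $V>0$. Suppose that $x_1,\ldots,x_R\in\T$ are $1/N$-separated and that
$$
|T_\va(x_i,y_i;N)|\ge V,\qquad i=1,\ldots,R,
$$
for some $y_1,\ldots,y_R\in\T$. Then $R\lle N^2V^{-4}+N^4V^{-10}$.
\end{lemma}

\begin{proof}
If $V>N^{1/2}$ then $R=0$, while if $V<N^{3/10}$ the result follows from $R\le N$. So we may assume that $D=N/V^2$ satisfies $1\le D\le N^{2/5}$, and that $N$ is large. We have to show that
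\begin{equation}\label{eq:goal}
R\lle D^2+D^5/N.
\end{equation}

Choose $\omega_i$ with $|\omega_i|=1$ and $\omega_iT_\va(x_i,y_i;N)\ge V$. Summing over $i$ and applying the Cauchy inequality in $n$, we obtain
\begin{align*}
R^2V^2&\le\sum_{n=1}^N\Bigl|\sum_{i=1}^R\omega_i\e(x_in+y_in^2)\Bigr|^2\\
&\le \exp(\pi)\sum_{i,j=1}^R|K(x_i-x_j,y_i-y_j)|.
\end{align*}
The terms with $|K|\le\frac12\exp(-\pi)V^2$ contribute at most $R^2V^2/2$. To each of the other terms we apply Lemma~\ref{lem:Gauss}, and we find that the resulting parameters satisfy
\begin{equation}\label{eq:HZ}
HZ\ll D^2(\log N)^2.
\end{equation}
There are $O((\log N)^2)$ such pairs $(H,Z)$. So for one of them we have
\begin{equation}\label{eq:dual}
R^2\lle D(HZ)^{-1/2}E,
\end{equation}
where $E$ is the number of $(i,j)$ such that $(x_i-x_j,y_i-y_j)$ satisfies~\eqref{eq:arc} for some $b,c,q$.

If $R\le Z$, then~\eqref{eq:goal} follows from~\eqref{eq:HZ}. Otherwise, we order the points so that $0\le x_1<\ldots<x_R<1$, and split them into $Z$ classes according to the residue of $i$ modulo $Z$. Put $N_1=N/Z$. By~\eqref{eq:HZ}, this is an integer and $N_1\ge H$.

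Consecutive $x_i$ in a class differ by at least $1/N_1$. So the union of any two classes has at most $4R/Z$ points, and at most $8$ of their first coordinates lie in any arc of length $1/N_1$. Furthermore $Z/N^2\le1/N_1^2$. Hence Lemma~\ref{lem:graph} applies to each such union with $N_1$ in place of $N$. Summing over the $Z^2$ pairs of classes, we derive
\begin{align*}
E&\lle Z^2\left((R/Z)^{3/2}H^{1/2}+(R/Z)^{7/4}H^{5/8}(N/Z)^{-1/4}\right)\\
&=(HZ)^{1/2}\left(R^{3/2}+R^{7/4}H^{1/8}N^{-1/4}\right).
\end{align*}
Substituting this in~\eqref{eq:dual} gives $R\lle D^2+D^4H^{1/2}/N$. Now~\eqref{eq:goal} follows from~\eqref{eq:HZ}.
\end{proof}

\section{Proofs of exponential sum bounds}

\subsection{Proof of Theorem~\ref{thm:cover}}\label{sec:cover}
After appending zero weights and rescaling, we may assume that $N$ is a power of $2$ and that $\|\va\|_2=1$. We treat the maximum over $M$ by the Rademacher--Menshov decomposition.

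Put $\ell=1+\log_2N$. For a dyadic interval $J=(j2^h,(j+1)2^h]\subseteq(0,N]$, let $\va_J$ be the sequence that equals $a_n$ on $J$ and vanishes elsewhere. Then $\sum_J\|\va_J\|_2^2=\ell$. Each interval $(0,M]$ is a disjoint union of at most $\ell$ dyadic intervals. So if $\sM_\va(x;N)\ge V$, then $x$ belongs to one of the sets
$$
\cX_J=\Bigl\{x\in\T:\ \max_y|T_{\va_J}(x,y;N)|\ge V/\ell\Bigr\},\qquad \va_J\ne0.
$$
Put $V_J=V/(\ell\|\va_J\|_2)$. Applying Lemma~\ref{lem:large} to a maximal $1/N$-separated subset of $\cX_J$, we see that $\cX_J$ is covered by $\lle N^2V_J^{-4}+N^4V_J^{-10}$ arcs of length $1/N$. Since $\sum_JV_J^{-2}=\ell^3V^{-2}$, we have
$$
\sum_JV_J^{-4}\le\ell^6V^{-4}\qquad\text{and}\qquad\sum_JV_J^{-10}\le\ell^{15}V^{-10},
$$
and the covering bound follows. Finally, $N^4V^{-10}\le N^2V^{-4}$ for $V\ge N^{1/3}$.

\subsection{Proof of Theorems~\ref{thm:ae} and~\ref{thm:dim}}
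First let $\bphi=(T,T^2)$, and put $N_i=2^i$. If $x\in\cX_{\va,\bphi,\alpha}$, then $\sM_\va(x;N_i)\ge(N_i/2)^\alpha$ for infinitely many $i$. Since
$$
\sum_{n\le N_i}|a_n|^2\le N_i^{1+o(1)},
$$
Theorem~\ref{thm:cover} shows that the set where $\sM_\va(x;N_i)\ge(N_i/2)^\alpha$ is covered by at most $N_i^{\gamma+o(1)}$ arcs of length $1/N_i$, where
$$
\gamma=\max\{4-4\alpha,\ 9-10\alpha\}.
$$
For any $\delta>\gamma$, the sum of the $\delta$-th powers of the lengths of all these arcs converges. Hence $\dim\cX_{\va,\bphi,\alpha}\le\gamma$.

In general, let $\varphi_1=A_1T+A_0$ and $\varphi_2=B_2T^2+B_1T+B_0$. Changing the sign of $y$, we may assume that $B_2>0$. With $n'=2B_2n+B_1$, the phase $x\varphi_1(n)+y\varphi_2(n)$ differs from
$$
\frac{A_1x}{2B_2}\,n'+\frac{y}{4B_2}\,(n')^2
$$
by a quantity independent of $n$, and the terms with $n'\le0$ contribute $O(1)$. So the first case applies, with any exponent smaller than $\alpha$, to a sequence of weights supported on the progression $n'\equiv B_1\pmod{2B_2}$. The map $x\mapsto A_1x/(2B_2)$ preserves Hausdorff dimension and $\gamma$ is continuous in $\alpha$. This proves Theorem~\ref{thm:dim}.

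In particular, $\cX_{\va,\bphi,\alpha}$ has measure zero for each $\alpha>4/5$. Letting $\alpha$ decrease to $4/5$ along a sequence, we obtain Theorem~\ref{thm:ae}.

\subsection{Proof of Corollary~\ref{cor:Lp}}
Let $\|\va\|_2=1$, so that $\sM_\va(x;N)\le N^{1/2}$. By Theorem~\ref{thm:cover}, for $N^{3/10}\le V\le N^{1/2}$ we have
$$
V^5\lambda(\{x:\ \sM_\va(x;N)\ge V\})\lle NV+N^3V^{-5}\le2N^{3/2}.
$$
The values below $N^{3/10}$ contribute at most $N^{3/2}$ to the fifth moment. Summing over dyadic $V$, we obtain
$$
\int_\T\sM_\va(x;N)^5\,dx\lle N^{3/2}.
$$
For $p>5$ we use $\sM_\va(x;N)^p\le N^{(p-5)/2}\sM_\va(x;N)^5$.

\subsection{Proof of Corollary~\ref{cor:Carl}}
For $j\ge1$ put
$$
F_j(x)=\max_{M<2^j}\,\sup_t\Bigl|\sum_{2^{j-1}\le|n|\le M}\widehat f(n)\e(nx+n^2t)\Bigr|.
$$
We apply Corollary~\ref{cor:Lp} to the positive and the negative frequencies separately, and get
$$
\|F_j\|_{L^5(\T)}\le2^{j(3/10-s+o(1))}\|f\|_{H^s}.
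$$
Hence $\sum_jF_j(x)<\infty$ for almost all $x$. For such $x$ the partial sums converge uniformly in $t$, so $u(x,t)$ is continuous in $t$. At $t=0$ they also converge to $f$ in $L^2(\T)$, so $u(x,0)=f(x)$ almost everywhere.

\section{Comments}

\subsection{Lower bounds}\label{sec:lower}
We recall the standard example, compare~\cite{Bak,Barr}. Let $a_n=1$, fix $\tau\ge2$, and suppose that $|x-b/q|\le q^{-\tau}$ with $q$ large. Take $y=1/(4q)$ and $N=4qP$, where $P=\lfloor q^{\tau-1}/40\rfloor$. Then
$$
T_\va(x,y;N)=\sum_{r=1}^{4q}\e\Bigl(xr+\frac{r^2}{4q}\Bigr)\sum_{j=0}^{P-1}\e(4qjx).
$$
The first factor differs by $O(1)$ from a Gauss sum of modulus $\sqrt{8q}$, and the second has modulus $\gg P$. Thus $|T_\va(x,y;N)|\gg N^{1-1/(2\tau)}$.

By Dirichlet's theorem, the choice $\tau=2$ shows that no exponent below $3/4$ is admissible. For $\tau>2$, the set of $x$ with infinitely many such approximations has dimension $2/\tau$, by the Jarn\'{\i}k--Besicovitch theorem. So Theorem~\ref{thm:dim} is optimal for $5/6\le\alpha<1$.

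\subsection{Higher degrees}
For $\bphi=(T,\ldots,T^d)$ and $k=1$, the mean value exponent~\eqref{eq:MV} equals $11/12$ for $d=3$ and $19/20$ for $d=4$. These values are not optimal either. The reason is much simpler than for $d=2$: the classical $TT^*$ argument and a known bound for unweighted sums already suffice.

\begin{prop}
For $d\in\{3,4\}$, $\bphi=(T,\ldots,T^d)$ and $k=1$, the exponent $1-2^{-d}$ is admissible.
\end{prop}

\begin{proof}
Let $S(x,\vy;N)$ be the sum with all weights equal to $1$. By a result of Baker, Chen and Shparlinski~\cite[Theorem~1.2]{BCS},
$$
\int_\T\sup_\vy|S(x,\vy;N)|\,dx\lle N^{1-2^{1-d}}.
$$
For a measurable function $\vy(x)$, let $A$ be the operator that maps $\va$ to the function $T_{\va,\bphi}(x,\vy(x);N)$. The kernel of $AA^*$ is $S(x-x',\vy(x)-\vy(x');N)$. So Schur's test gives
$$
\int_\T\sup_\vy|T_{\va,\bphi}(x,\vy;N)|^2dx\lle N^{1-2^{1-d}}\|\va\|_2^2.
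$$
By the dyadic decomposition of Section~\ref{sec:cover}, the same bound holds with a maximum over all lengths $M\le N$ inside the integral. The Borel--Cantelli lemma, applied along $N=2^i$, completes the proof.
\end{proof}

We have no improvement of~\eqref{eq:MV} for general weights in the other cases.

\subsection{The remaining gap}
The least admissible exponent for $\bphi=(T,T^2)$ and $k=1$ lies in $[3/4,4/5]$. We expect it to be $3/4$, in line with~\eqref{eq:Dem}, but we have not been able to prove this.

The proof of Lemma~\ref{lem:large} shows that it would be enough to remove the second term from Lemma~\ref{lem:graph}. That term comes from the summand $H^3/(g^2N^2)$ in~\eqref{eq:L}, which allows for triangles whose three fractions nearly, but not exactly, sum to an integer. Without this summand the argument would end at Step~3. Our treatment of such triangles gives no information once $H$ exceeds $N^{4/5}$, whereas the conjecture requires $H$ up to $N^{1-\eps}$.

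\end{document}
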